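\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\ing}{\mathrm{in}}

\title{Optimal Graph $p$-Sparsifiers via Metric Compression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many edges of a weighted graph must be kept in order to preserve the energy $\sum_{uv}w_{uv}|x_u-x_v|^p$ of every vector $x$ up to a factor of $1\pm\epsilon$? For every fixed $p>2$, we show that the answer for $n$-vertex graphs is $\Theta(\min\{\epsilon^{-p}n,\,n^2\})$.

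This extends the linear-size sparsifiers of Batson, Spielman and Srivastava to all finite exponents, and answers a question of Naor (S\'eminaire Bourbaki, 2011). The proof reduces sparsification to a compression problem for $\ell_p$ metrics, and solves that problem with the relative location method of Indyk and Wagner.
\end{abstract}

\section{Introduction}
A weighted graph measures how much a function on its vertices varies, by summing the $p$-th powers of its differences across edges. The exponent determines which features of the graph this energy sees. It captures cuts when $p=1$, electrical flows when $p=2$, and shortest paths as $p\to\infty$. The exponents between $2$ and $\infty$ arise in $p$-norm flow problems~\cite{ABKS21,KK21} and in the Poincar\'e inequalities that govern embeddings into $L_p$~\cite{Mat97,MN14}.

In all of these settings one would like to replace a dense graph by a sparse one with nearly the same energy. For $p\leq2$ this is well understood. A sequence of works~\cite{BK96,ST11,SS11} led to the theorem of Batson, Spielman and Srivastava~\cite{BSS12} that a linear number of edges suffices. Their proof tracks eigenvalues, and so depends on the energy being a quadratic form.

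In the closing section of his survey of that theorem, Naor~\cite{Nao11} raised the following question: \emph{For $p>2$, does every graph have a sparsifier with a linear number of edges that preserves the energy up to a constant factor, or even up to $1\pm\epsilon$?} We show that it does, and we determine the optimal dependence on $\epsilon$.

\subsection{Problem definition}
Graphs are undirected and simple, with positive edge weights. The \emph{$p$-energy} of $x\in\R^V$ in a graph $G=(V,E,w)$ is
\[ \En_G(x)=\sum_{uv\in E}w_{uv}|x_u-x_v|^p . \]

\begin{definition}[$p$-sparsifier]\label{def:sparsifier}
A \emph{$(p,\epsilon)$-sparsifier} of $G=(V,E,w)$ is a graph $H=(V,E',w')$ with $E'\subseteq E$, such that for every $x\in\R^V$,
\begin{equation}\label{eq:sparsifier}
(1-\epsilon)\En_G(x)\leq\En_H(x)\leq(1+\epsilon)\En_G(x).
\end{equation}
\end{definition}

\paragraph{The case $p\leq2$.}
As noted in~\cite{Nao11}, a sparsifier for one exponent is also a sparsifier for all smaller exponents (see Section~\ref{sec:other}). Hence $O(\epsilon^{-2}n)$ edges suffice for every $p\leq2$, by~\cite{BSS12}. An example in~\cite{Nao11} shows that one cannot pass to larger exponents in this way, even if a constant-factor loss is allowed.

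\paragraph{The case $p>2$.}
The weighted difference vectors $(w_{uv}^{1/p}(x_u-x_v))_{uv\in E}$ form a subspace of $\ell_p$ of dimension less than $n$. The subspace embedding theorem of Bourgain, Lindenstrauss and Milman~\cite{BLM89} therefore gives sparsifiers with $O_{p,\epsilon}(n^{p/2}\log n)$ edges. For general subspaces the exponent $p/2$ cannot be lowered~\cite{BDGJN77}, so once $p\geq4$ this approach is no better than keeping every edge. To our knowledge, no linear bound for general graphs was known for any $p>2$ and any constant approximation factor.

\subsection{Our results}
Throughout, $p>2$ is fixed, and the constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ may depend on it.

\begin{theorem}[$p$-sparsification]\label{thm:main}
Let $p>2$ and $0<\epsilon\leq1/2$. Every weighted graph on $n$ vertices has a $(p,\epsilon)$-sparsifier with $O(\epsilon^{-p}n)$ edges. Every $(p,\epsilon)$-sparsifier of the complete graph on $n\geq2$ vertices has $\Omega(\min\{\epsilon^{-p}n,\,n^2\})$ edges.
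\end{theorem}

The upper bound does not depend on the range of the weights. It is an existence statement: our proof does not give a polynomial-time algorithm for finding the sparsifier.

Naor also asked about functions with values in other metric spaces. Integrating~\eqref{eq:sparsifier} shows that a $(p,\epsilon)$-sparsifier preserves sums of $p$-th powers of $L_p$ distances. We obtain linear size for all smaller powers as well. This includes the power $2$, which is the one commonly used to define nonlinear spectral gaps~\cite{MN14}.

\begin{theorem}[$L_p$-valued functions]\label{thm:vector}
Let $p>2$, $0<s\leq p$ and $0<\epsilon\leq1/2$. Every weighted graph on $n$ vertices has a reweighted subgraph with $\epsilon^{-O_{p,s}(1)}n$ edges that preserves $\sum_{uv}w_{uv}\norm{x_u-x_v}_p^s$ up to a factor of $1\pm\epsilon$, for all $x:V\to L_p$.
\end{theorem}

Both upper bounds come from a result on metric compression. In the version we need, upper bounds on the distances are known in advance, and the sketch only has to refine them.

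\begin{definition}[refinement sketching]\label{def:refinement}
Let $\rho$ be a metric on an $n$-point set $V$. A \emph{refinement sketch} consists of two procedures, both of which may depend on $\rho$ and on the desired accuracy.
\begin{itemize}
\item The sketching algorithm receives points $x_u\in\R^d$, $u\in V$, of arbitrary dimension $d$, such that $\norm{x_u-x_v}_p\leq\rho(u,v)$ for all $u,v$. It outputs a random bitstring.
\item The estimation algorithm is deterministic and receives only the bitstring. For all $u\neq v$ it outputs an estimate $\widetilde P_{uv}\geq0$ of $\norm{x_u-x_v}_p^p$.
\end{itemize}
\end{definition}

\begin{theorem}[$\ell_p$-metric refinement]\label{thm:sketch}
For every $p>2$, $0<\epsilon\leq1$ and $n$-point metric $\rho$, there is a refinement sketch of expected length $O(\epsilon^{-p}n)$ bits, such that for all $u\neq v$,
\[ \E\left|\widetilde P_{uv}-\norm{x_u-x_v}_p^p\right|\leq\epsilon\cdot\rho(u,v)^p . \]
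\end{theorem}

The number of bits per point is independent of $n$, of the dimension and of the aspect ratio. It will become the average degree of the sparsifier.

\subsection{Additional related work}

\begin{table}\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{cccc}\toprule
Reference & Exponent & Number of edges & Approximation \\ \midrule
\cite{BSS12,Nao11} & $p\leq2$ & $O(\epsilon^{-2}n)$ & $1\pm\epsilon$ \\
\cite{BLM89} & $p>2$ & $O_\epsilon(n^{p/2}\log n)$ & $1\pm\epsilon$ \\
\cite{WY23} & $p>2$ & $\widetilde O(\epsilon^{-2}\mathfrak S^{2-2/p})$ & $1\pm\epsilon$ \\
\cite{ABKS21} & $p>2$ & $\widetilde O(n)$ & $\mathrm{poly}(n)$ \\ \midrule
Theorem~\ref{thm:main} & $p>2$ & $\Theta(\min\{\epsilon^{-p}n,\,n^2\})$ & $1\pm\epsilon$ \\
\bottomrule
\end{tabular}
\caption{Sparsifiers for the $p$-energy, for fixed $p$. The total $\ell_p$ sensitivity $\mathfrak S$ of a connected graph is at least $n-1$~\cite{KK21}.}
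\label{tbl:bounds}
\end{table}

\paragraph{Graph energies and flows.}
Adil, Bullins, Kyng and Sachdeva~\cite{ABKS21} sparsify $p$-energies using spanners. Their construction is fast and is designed for growing $p$; for fixed $p$ it loses a polynomial factor. Kalman and Krauthgamer~\cite{KK21} study the dual $\ell_q$ flow problem, where $1/p+1/q=1$, and obtain sparsifiers with $\widetilde O(\epsilon^{-5}n^{p/2})$ edges for $4/3<q<2$. Corollary~\ref{cor:flows} makes this linear in $n$ for all $1<q<2$. For the special case of product weights, constant-factor $p$-sparsifiers follow from Matou\v{s}ek's extrapolation argument~\cite{Mat97}, an observation that~\cite{Nao11} attributes to Klartag.

\paragraph{Sampling.}
Woodruff and Yasuda~\cite{WY23} bound the number of sampled coordinates needed to preserve a subspace of $\ell_p$ in terms of its total sensitivity (see Table~\ref{tbl:bounds}). Gu\'edon and Rudelson~\cite{GR07} give sampling bounds based on uniform convexity. Logarithmic factors are inherent in such bounds, since a uniform sample of $o(n\log n)$ edges of the complete graph typically leaves isolated vertices.

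\paragraph{Partial coloring.}
Reis and Rothvoss~\cite{RR20} showed that linear-size spectral sparsifiers can be obtained by iterating the partial coloring method of discrepancy theory~\cite{Spe85,Glu89}, and we follow their iteration. Recent work on sharp sparsification bounds covers subspaces of $\ell_1$~\cite{RR26}, abelian Cayley graphs~\cite{BKMT26} and general subspaces of $L_p$~\cite{PT26}. Our route from covering numbers to partial colorings (Lemma~\ref{lmm:coloring}) is an elementary counterpart of Gluskin's volume argument, applied on the polar side. It is close in spirit to the relation between covering numbers and coordinate projections in~\cite{RV06}.

\paragraph{Metric compression.}
Indyk and Wagner~\cite{IW22} determined the number of bits needed to store all distances of a Euclidean point set up to $1\pm\epsilon$. Their key idea is to store each point by its displacement from a nearby point, called its \emph{ingress}, which is chosen from a hierarchy. A coarse description of the metric fixes the hierarchy, and randomized encodings of the displacements then supply the precision. Our sketch follows this plan. For $p>2$ the size of their sketch grows linearly with the dimension, so the displacements have to be encoded differently.

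\subsection{Technical overview}
\paragraph{From compression to sparsification.}
Suppose $G$ has $m$ edges, and let $\gamma=(n/m)^{1/p}$. It suffices to remove a quarter of the edges at relative error $O(\gamma)$, since the errors of successive rounds form a geometric series. We multiply the weights by $1+\chi_e$, where $\chi\in[-1,1]^E$ has many coordinates equal to $-1$. The vector $\chi$ must be nearly orthogonal to every vector of edge energies, and hence to their convex hull $D$. A minimax argument provides such a $\chi$ if each point of $D$ can be specified with $O(m)$ bits, up to error $\gamma/m$ per coordinate.

A point of $D$ lists the weighted $p$-th powers of the edge lengths in an embedding of $G$ into $\ell_p$. Specifying it is therefore a metric compression problem. We first spend $O(m)$ bits on rough upper bounds for these lengths, which define the metric $\rho$. Theorem~\ref{thm:sketch} then refines them using $O(\gamma^{-p}n)=O(m)$ more bits.

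\paragraph{The sketch.}
We rescale the coordinates at random so that $\ell_p$ norms turn into maxima, as in~\cite{AKO11,And17}. After rescaling, a displacement of length $r$ has about $\delta^{-p}$ entries larger than $\delta r$, and only those need to be stored. Ingresses are taken from the sampling hierarchy of Thorup and Zwick~\cite{TZ06}. It expresses $x_u-x_v$ as a sum of displacements, where those at level $\ell$ are at most $3^\ell$ times longer than $\rho(u,v)$. Higher levels need higher precision, but they contain so few points that this is affordable.

The main difficulty is to say \emph{which} entries are stored. A route may have about $\log n$ levels and involve polynomially many entries, so names that distinguish all of them would cost $\log n$ bits each. We use random names that are short at low levels and long at high levels. The estimation algorithm adds up the displacements from the top level down. Most large entries cancel at each level. The algorithm deletes what has become small, and can then shorten the names of the few remaining entries without confusing them.

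\paragraph{The dependence on $\epsilon$.}
Two more steps give the exact exponent. At the bottom level, where even $\log(1/\delta)$ bits per entry are too many, we use a hash table as in~\cite{CCF02}. The result is a sketch with $O(\delta^{-p}n)$ bits that recovers one random maximum up to error $\delta$. Averaging $\epsilon^{-2}$ such sketches would cost $\epsilon^{-p-2}n$ bits. Instead we use multilevel Monte Carlo estimation~\cite{Hei01,Gil08}, with many coarse sketches and few fine ones, which costs $O(\epsilon^{-p}n)$ bits because $p>2$.

\subsection{Paper organization}
Section~\ref{sec:prelim} introduces the random rescaling. Section~\ref{sec:sketch} constructs the basic sketch, and Section~\ref{sec:average} derives Theorem~\ref{thm:sketch} from it. Section~\ref{sec:sparsify} proves the upper bound in Theorem~\ref{thm:main}. Section~\ref{sec:other} treats flows and proves Theorem~\ref{thm:vector}. The lower bound is in Section~\ref{sec:lower}.

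\section{Preliminaries}\label{sec:prelim}
We write $\norm{\cdot}$ for the $\ell_p$ norm and $\log$ for the logarithm in base $2$. Until the end of Section~\ref{sec:average}, fix $\rho$ and points $x_u\in\R^d$ as in Definition~\ref{def:refinement}.

\subsection{Poisson rescaling}
Let $\mu$ be the measure on $\Omega=[d]\times(0,\infty)$ that is the product of the counting measure and $p\,t^{-p-1}dt$. Let $\Pi\subset\Omega$ be a Poisson point process with intensity $\mu$. We call its elements \emph{indices}. We use the following standard facts (see, e.g.,~\cite{LP17}). For a measurable $S\subseteq\Omega$ we have $\Pr[\Pi\cap S=\emptyset]=e^{-\mu(S)}$, and for measurable $f,g\geq0$,
\begin{equation}\label{eq:campbell}
\E\sum_{i\in\Pi}f(i)=\int f\,d\mu,\qquad
\E\sum_{i,i'\in\Pi,\ i\neq i'}f(i)g(i')=\int f\,d\mu\int g\,d\mu .
\end{equation}

For $u,v\in V$, the \emph{displacement} $Z_{uv}:\Omega\to\R$ is defined by $Z_{uv}(j,t)=t\cdot(x_u-x_v)_j$. Displacements are additive: $Z_{uv}=Z_{ua}+Z_{av}$ and $Z_{vu}=-Z_{uv}$. For every $\lambda>0$,
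\begin{equation}\label{eq:tail}
\mu\{|Z_{uv}|\geq\lambda\}=\mu\{|Z_{uv}|>\lambda\}=\frac{\norm{x_u-x_v}^p}{\lambda^p}\leq\frac{\rho(u,v)^p}{\lambda^p}.
\end{equation}
In particular, almost surely only finitely many indices exceed any positive threshold.

Let $\psi(z)=\min\{1,\max\{0,|z|-1\}\}$. This function is $1$-Lipschitz and vanishes on $[-1,1]$. For $u\neq v$, define the \emph{truncated maximum}
\[ M_{uv}=\max_{i\in\Pi}\ \psi\left(\frac{Z_{uv}(i)}{\rho(u,v)}\right)\in[0,1]. \]
Here and below, a maximum over the empty set is $0$. The mean of $M_{uv}$ determines the distance.

\begin{lemma}\label{lmm:mean}
Let $F(\sigma)=\int_1^2(1-e^{-\sigma\lambda^{-p}})\,d\lambda$. Then $\E M_{uv}=F\left(\norm{x_u-x_v}^p/\rho(u,v)^p\right)$, and $F'\geq2^{-p}/e$ on $[0,1]$.
\end{lemma}
\begin{proof}
We have $\E M_{uv}=\int_1^2\Pr[\exists i\in\Pi:|Z_{uv}(i)|>\lambda\rho(u,v)]\,d\lambda$, and~\eqref{eq:tail} gives the formula. The bound on $F'$ follows by differentiating under the integral.
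\end{proof}

\subsection{Rounding}
Let $[z]_\eta$ denote $z$ rounded toward zero to an integer multiple of $\eta$. Rounded displacements are sparse, and their entries are typically small multiples of $\eta$.

\begin{claim}\label{clm:rounding}
Let $a\neq b$, $\delta>0$, $\eta=\delta\rho(a,b)$ and $K=|[Z_{ab}]_\eta|/\eta$. Then $\mu\{K\neq0\}\leq\delta^{-p}$ and $\int K\,d\mu\leq\int K^2\,d\mu=O(\delta^{-p})$.
\end{claim}
\begin{proof}
The function $K$ takes nonnegative integer values, and $\mu\{K\geq k\}\leq(k\delta)^{-p}$ for every integer $k\geq1$ by~\eqref{eq:tail}. Hence $\int K^2d\mu\leq\delta^{-p}\sum_{k\geq1}(2k-1)k^{-p}$. The series converges since $p>2$.
\end{proof}

\section{The relative location sketch}\label{sec:sketch}
In this section we sketch the truncated maxima of a single draw of $\Pi$.

\begin{proposition}\label{prp:basic}
Let $0<\delta\leq1/60$. From the points, the process $\Pi$ and additional randomness, one can produce a bitstring of expected length $O(\delta^{-p}n)$ with the following property. The bitstring, $\rho$ and $\delta$ determine values $\widetilde M_{uv}\in[0,1]$ such that $\E(\widetilde M_{uv}-M_{uv})^2=O(\delta^2)$ for all $u\neq v$.
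\end{proposition}

The expectations are over both $\Pi$ and the additional randomness.

\subsection{Hierarchy construction}
A \emph{hierarchy} is a finite chain $V=A_0\supseteq A_1\supseteq\cdots$ that ends with the empty set. As in~\cite{TZ06}, the \emph{bunch} of $a\in A_\ell$ at level $\ell$ is
\[ B_\ell(a)=\{b\in A_\ell\setminus\{a\}:\rho(a,b)<\rho(a,A_{\ell+1})\}, \]
where $\rho(a,\emptyset)=\infty$. If $A_{\ell+1}\neq\emptyset$, the \emph{ingress} $\ing_\ell(a)$ is a nearest point to $a$ in $A_{\ell+1}$, with ties broken in a fixed way. A \emph{link} at level $\ell$ is an ordered pair $(a,b)$ with $a\in A_\ell$, such that either $b\in B_\ell(a)$ (a \emph{bunch link}) or $b=\ing_\ell(a)\neq a$ (an \emph{ingress link}). Let $n_\ell$ be the number of links at level $\ell$, and let $\Gamma=2\cdot12^p$.

\begin{lemma}\label{lmm:hierarchy}
There is a hierarchy with $n_0\leq3n/\delta$ and $\sum_{\ell\geq1}\Gamma^\ell n_\ell\leq12\Gamma^2\delta n$.
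\end{lemma}
\begin{proof}
Form $A_{\ell+1}$ by keeping each point of $A_\ell$ independently with probability $\beta_\ell$, where $\beta_0=\delta$ and $\beta_\ell=1/(2\Gamma)$ for $\ell\geq1$. The chain almost surely reaches the empty set. Condition on $A_\ell$, fix $a\in A_\ell$, and order $A_\ell$ by distance from $a$. The bunch of $a$ lies in the initial run of points that are not kept, and this run has expected length at most $1/\beta_\ell-1$. There is at most one ingress link from $a$, so $\E n_\ell\leq\E|A_\ell|/\beta_\ell$.

Thus $\E n_0\leq n/\delta$, and $\E n_\ell\leq\delta n(2\Gamma)^{2-\ell}$ for $\ell\geq1$. The latter gives $\E\sum_{\ell\geq1}\Gamma^\ell n_\ell\leq4\Gamma^2\delta n$. By Markov's inequality, each of the two claimed bounds fails with probability at most $1/3$.
\end{proof}

We fix one such hierarchy as a function of $\rho$ and $\delta$. It does not need to be stored.

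\subsubsection{Routes}
The \emph{route} of a pair $u\neq v$ starts with $u_0=u$ and $v_0=v$. Given $u_\ell,v_\ell\in A_\ell$, it stops if $u_\ell=v_\ell$, or if one of them lies in the level-$\ell$ bunch of the other. If it does not stop, then by the definition of bunches,
\begin{equation}\label{eq:continue}
\rho(u_\ell,A_{\ell+1})\leq\rho(u_\ell,v_\ell)\qquad\text{and}\qquad\rho(v_\ell,A_{\ell+1})\leq\rho(u_\ell,v_\ell).
\end{equation}
In particular $A_{\ell+1}\neq\emptyset$, and we continue with $u_{\ell+1}=\ing_\ell(u_\ell)$ and $v_{\ell+1}=\ing_\ell(v_\ell)$. Since the hierarchy is finite, the route stops at some level $k$.

\begin{claim}\label{clm:route}
Let $r=\rho(u,v)$. For $\ell\leq k$ we have $\rho(u_\ell,v_\ell)\leq3^\ell r$. For $\ell<k$, both $\rho(u_\ell,u_{\ell+1})$ and $\rho(v_\ell,v_{\ell+1})$ are at most $3^\ell r$.
\end{claim}
\begin{proof}
By induction on $\ell$, using~\eqref{eq:continue} and the triangle inequality.
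\end{proof}

\subsection{Link annotations: Names, lists, and tables}
The \emph{precision} at level $\ell$ is $\delta_\ell=12^{-\ell}\delta$. The \emph{rounded displacement} of a level-$\ell$ link $(a,b)$ is
\[ R^\ell_{ab}=[Z_{ab}]_{\delta_\ell\rho(a,b)}, \]
and we put $R^\ell_{aa}=0$. A value of $R^\ell_{ab}$ is stored as the integer obtained by dividing it by $\delta_\ell\rho(a,b)$, written in signed unary.

\subsubsection{Names}
Assign to every index $i\in\Pi$ an independent, uniformly random infinite bitstring. The \emph{$\ell$-name} of $i$ consists of the first
\[ h_\ell=\lceil(2p+2)\log(1/\delta_\ell)\rceil \]
bits of this string. The \emph{bucket} of $i$ consists of the first $\lceil p\log(1/\delta)\rceil$ bits. A name therefore determines all names of lower levels, as well as the bucket. The number of buckets is between $\delta^{-p}$ and $2\delta^{-p}$.

\subsubsection{Stored information}
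The sketch goes over the links $(a,b)$ in a fixed order and stores the following.
\begin{itemize}
\item For a link at level $\ell\geq1$: a \emph{list} with one entry for each $i\in\Pi$ such that $R^\ell_{ab}(i)\neq0$. The entry holds the $\ell$-name of $i$ and the value $R^\ell_{ab}(i)$.
\item For a bunch link at level $0$: the number $[M_{ab}]_\delta$, using $O(\log(1/\delta))$ bits.
\item For an ingress link at level $0$: a \emph{heavy list} and a \emph{table}. The heavy list holds the $0$-names of all $i\in\Pi$ with $|Z_{ab}(i)|>\rho(a,b)/3$. The table holds, for each bucket, a value $R^0_{ab}(i)$ of largest magnitude among the indices $i$ in that bucket, or $0$ if there is no nonzero value.
\end{itemize}
Each $a\in V$ has at most one ingress link at level $0$, so we may speak of the heavy list and the table of $a$. Let $T_a(i)$ be the value in the table of $a$ at the bucket of $i$. If $\ing_0(a)=a$, the heavy list of $a$ is empty and $T_a=0$.

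\subsection{Sketch size}
\begin{lemma}\label{lmm:size}
The expected length of the sketch is $O(\delta^{-p}n)$.
\end{lemma}
\begin{proof}
Delimiters take $O(1)$ bits per list and per entry, and they make the whole sketch self-delimiting. By Claim~\ref{clm:rounding} and~\eqref{eq:campbell}, the list of a link at level $\ell\geq1$ has at most $\delta_\ell^{-p}$ entries in expectation, and its values take $O(\delta_\ell^{-p})$ bits in expectation. Since $h_\ell=O(2^\ell\log(1/\delta))$, its expected length is $O(\delta_\ell^{-p}h_\ell)=O(\Gamma^\ell\delta^{-p}\log(1/\delta))$. By Lemma~\ref{lmm:hierarchy}, all these lists together take
\[ O(\delta n\cdot\delta^{-p}\log(1/\delta))=O(\delta^{-p}n) \]
bits. The bunch links at level $0$ take $O(n\delta^{-1}\log(1/\delta))=O(\delta^{-p}n)$ bits.

There are at most $n$ ingress links at level $0$. By~\eqref{eq:tail}, a heavy list holds at most $3^p$ names in expectation, each of length $O(\log(1/\delta))$. A table has $O(\delta^{-p})$ cells, and each index contributes its value to at most one of them. By Claim~\ref{clm:rounding}, its expected length is $O(\delta^{-p})$.
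\end{proof}

\subsection{Estimating the maxima}
Fix $u\neq v$, let $r=\rho(u,v)$, and let $k$ be the level at which their route stops. If $k=0$, then $(u,v)$ or $(v,u)$ is a bunch link at level $0$. We return the stored number, which is within $\delta$ of $M_{uv}$. From now on assume $k\geq1$.

Let $\eta_\ell=4^{-\ell}\delta r$. By Claim~\ref{clm:route}, every level-$\ell$ link $(a,b)$ on the route satisfies
\begin{equation}\label{eq:linkerror}
|R^\ell_{ab}-Z_{ab}|\leq\delta_\ell\cdot3^\ell r=\eta_\ell\qquad\text{everywhere on }\Omega.
\end{equation}

\subsubsection{Surrogate displacements}
We first describe the computation as if the true identities of the indices were available. Let $W_k=R^k_{u_kv_k}$ if $u_k=v_k$ or $v_k\in B_k(u_k)$, and let $W_k=-R^k_{v_ku_k}$ otherwise. For $\ell=k-1,\ldots,0$, define functions on $\Omega$ by
\[ U_\ell=W_{\ell+1}\cdot\mathbf 1\{|W_{\ell+1}|>3\eta_\ell\},\qquad
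W_\ell=R^\ell_{u_\ell u_{\ell+1}}+U_\ell-R^\ell_{v_\ell v_{\ell+1}} . \]
The function $W_\ell$ serves as a surrogate for $Z_{u_\ell v_\ell}$. The next lemma bounds its error. It also shows that the support of $U_\ell$ is controlled by a single displacement, however many levels lie above $\ell$.

\begin{lemma}\label{lmm:surrogate}
The following hold everywhere on $\Omega$.
\begin{enumerate}
\item[(i)] For $\ell\leq k$, $|W_\ell-Z_{u_\ell v_\ell}|\leq8\eta_\ell$.
\item[(ii)] For $\ell<k$, $|U_\ell-Z_{u_{\ell+1}v_{\ell+1}}|\leq5\eta_\ell$.
\item[(iii)] For $\ell<k$, if $U_\ell(i)\neq0$ then $|Z_{u_{\ell+1}v_{\ell+1}}(i)|>\eta_\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) for $\ell=k$ follows from~\eqref{eq:linkerror}. Suppose (i) holds for $\ell+1$. Since $8\eta_{\ell+1}=2\eta_\ell$, we have $|W_{\ell+1}-Z_{u_{\ell+1}v_{\ell+1}}|\leq2\eta_\ell$. Zeroing the values of magnitude at most $3\eta_\ell$ then gives (ii) and (iii). Finally,
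\[ Z_{u_\ell v_\ell}=Z_{u_\ell u_{\ell+1}}+Z_{u_{\ell+1}v_{\ell+1}}-Z_{v_\ell v_{\ell+1}}, \]
so (ii) and~\eqref{eq:linkerror} give $|W_\ell-Z_{u_\ell v_\ell}|\leq7\eta_\ell$.
\end{proof}

For $0\leq\ell<k$, let $S_\ell\subseteq\Omega$ be the union of the supports of $R^\ell_{u_\ell u_{\ell+1}}$, $R^\ell_{v_\ell v_{\ell+1}}$ and $U_\ell$. These sets are not random. Let $\mathcal G$ be the event that for every $\ell<k$, the indices in $\Pi\cap S_\ell$ have distinct $\ell$-names.

\begin{lemma}\label{lmm:names}
$\Pr[\mathcal G]\geq1-O(\delta^2)$.
\end{lemma}
\begin{proof}
By Claim~\ref{clm:rounding}, Lemma~\ref{lmm:surrogate}(iii), Claim~\ref{clm:route} and~\eqref{eq:tail},
\[ \mu(S_\ell)\leq2\delta_\ell^{-p}+(3^{\ell+1}r/\eta_\ell)^p=(2+3^p)\delta_\ell^{-p}. \]
By~\eqref{eq:campbell}, the expected number of pairs in $\Pi\cap S_\ell$ with equal $\ell$-names is at most $\mu(S_\ell)^22^{-h_\ell}=O(\delta_\ell^2)$. The sum over $\ell$ is $O(\delta^2)$.
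\end{proof}

\subsubsection{Estimation algorithm}
The algorithm computes the route from $\rho$, and maintains a working list of names and values. It starts from the stored list of the bunch link between $u_k$ and $v_k$, with the sign used in $W_k$. If $u_k=v_k$, it starts from the empty list. For $\ell=k-1,\ldots,0$ it does the following.
\begin{enumerate}
\item Delete the entries whose value has magnitude at most $3\eta_\ell$, and cut the remaining names to $h_\ell$ bits.
\item If $\ell\geq1$, append the list of $(u_\ell,u_{\ell+1})$ and the negated list of $(v_\ell,v_{\ell+1})$. (The list of a pair of equal points is empty.) Merge entries with equal names by adding their values, and drop the zeros.
\end{enumerate}
A $0$-name is a \emph{candidate} if it appears in the heavy list of $u$ or of $v$, or if it has a value of magnitude greater than $r/4$ in the final working list. For each candidate, the algorithm forms a number $z$ as follows. It takes the total value of that name in the final list, adds the entry of the table of $u$ at the corresponding bucket, and subtracts that of $v$. The output $\widetilde M_{uv}$ is the maximum of $\psi(z/r)$ over the candidates.

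\begin{lemma}\label{lmm:estimation}
$\E(\widetilde M_{uv}-M_{uv})^2=O(\delta^2)$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the set of indices $i\in\Pi$ for which
\[ |Z_{uu_1}(i)|>\rho(u,u_1)/3\quad\text{or}\quad|Z_{vv_1}(i)|>\rho(v,v_1)/3\quad\text{or}\quad|U_0(i)|>r/4 . \]
Since $\delta<1/3$, we have $\mathcal C\subseteq S_0$. Since $5\eta_0\leq r/12$, Lemma~\ref{lmm:surrogate}(ii) and Claim~\ref{clm:route} show that every index $i\notin\mathcal C$ satisfies $|Z_{uv}(i)|\leq r/3+r/3+(r/4+r/12)=r$. Therefore
\begin{equation}\label{eq:truemax}
M_{uv}=\max_{i\in\mathcal C}\psi(Z_{uv}(i)/r).
\end{equation}

Suppose $\mathcal G$ holds. By downward induction on $\ell$, the working list after step 1 has exactly one entry for each index in the support of $U_\ell$, holding its $\ell$-name and its value, and the same is true of $W_\ell$ after step 2. Indeed, all entries involved in step 2 come from indices in $S_\ell$, so two of them are merged exactly when they come from the same index. For the same reason, the candidates correspond one-to-one to the indices in $\mathcal C$, and
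\begin{equation}\label{eq:estmax}
\widetilde M_{uv}=\max_{i\in\mathcal C}\psi\left(\frac{T_u(i)+U_0(i)-T_v(i)}{r}\right).
\end{equation}
Write $R_u=R^0_{uu_1}$ and $\Delta_u=\max_{i\in\mathcal C}|T_u(i)-R_u(i)|$, and similarly for $v$. Recall that $W_0=R_u+U_0-R_v$. Comparing~\eqref{eq:truemax} with~\eqref{eq:estmax} and using Lemma~\ref{lmm:surrogate}(i), we get
\begin{equation}\label{eq:onG}
|\widetilde M_{uv}-M_{uv}|\leq8\delta+(\Delta_u+\Delta_v)/r\qquad\text{on }\mathcal G.
\end{equation}

Next we bound $\E\Delta_u^2$, without conditioning on $\mathcal G$. We may assume $u\neq u_1$, since otherwise $\Delta_u=0$. If $T_u(i)\neq R_u(i)$, then $T_u(i)=R_u(i')$ for another index $i'$ in the same bucket, with $|R_u(i')|\geq|R_u(i)|$. Hence
\[ \Delta_u^2\leq4\sum_{i\in\mathcal C}\ \sum_{i'\in\Pi\setminus\{i\}}R_u(i')^2\cdot\mathbf 1\{i\text{ and }i'\text{ have the same bucket}\}. \]
Given $\Pi$, two distinct indices share a bucket with probability at most $\delta^p$. By Lemma~\ref{lmm:surrogate}(ii), $\mathcal C$ is contained in the fixed set
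\[ S=\{|Z_{uu_1}|>\rho(u,u_1)/3\}\cup\{|Z_{vv_1}|>\rho(v,v_1)/3\}\cup\{|Z_{u_1v_1}|>r/6\}, \]
and $\mu(S)\leq2\cdot3^p+18^p$ by~\eqref{eq:tail}. Now~\eqref{eq:campbell} and Claim~\ref{clm:rounding} give
\[ \E\Delta_u^2\leq4\delta^p\mu(S)\int R_u^2\,d\mu=O\left(\delta^p\cdot(\delta r)^2\cdot\delta^{-p}\right)=O(\delta^2r^2). \]
The same bound holds for $v$. Outside $\mathcal G$ the error of $\widetilde M_{uv}$ is at most $1$, so the lemma follows from~\eqref{eq:onG} and Lemma~\ref{lmm:names}.
\end{proof}

Lemmas~\ref{lmm:size} and~\ref{lmm:estimation} prove Proposition~\ref{prp:basic}.

\section{Distance estimation}\label{sec:average}
We now prove Theorem~\ref{thm:sketch}. By Lemma~\ref{lmm:mean}, the task is to estimate the means $\E M_{uv}$.

\paragraph{The sketch.}
Let $J\geq0$ be an integer to be chosen below, and let $\alpha=(p+2)/2$, so that $2<\alpha<p$. Denote by $\widetilde M^{(j)}_{uv}$ the estimate of Proposition~\ref{prp:basic} with $\delta=2^{-j}/60$, and put $\widetilde M^{(-1)}_{uv}=0$. For every $j=0,\ldots,J$ we perform $N_j=\lceil2^{\alpha(J-j)}\rceil$ trials, with all trials independent. Each trial draws one process $\Pi$ and stores its sketch with $\delta=2^{-j}/60$. If $j\geq1$, it also stores a sketch of the same $\Pi$ with $\delta=2^{-(j-1)}/60$. The expected total length is
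\[ \sum_{j=0}^JN_j\cdot O(2^{pj}n)=O(2^{pJ}n)\sum_{j=0}^J2^{-(p-\alpha)(J-j)}=O(2^{pJ}n). \]

\paragraph{The estimate.}
Fix $u\neq v$. Let $Y_j$ be the average of $\widetilde M^{(j)}_{uv}-\widetilde M^{(j-1)}_{uv}$ over the $N_j$ trials, and let $Y=\sum_{j=0}^JY_j$. The expectations telescope, so $\E Y=\E\widetilde M^{(J)}_{uv}$, which is within $O(2^{-J})$ of $\E M_{uv}$. For $j\geq1$, the two estimates in a trial approximate the same $M_{uv}$. Therefore $\E(\widetilde M^{(j)}_{uv}-\widetilde M^{(j-1)}_{uv})^2=O(4^{-j})$, and this bound is trivial for $j=0$. By independence,
\[ \mathrm{Var}(Y)=\sum_{j=0}^JO(4^{-j}/N_j)=O(4^{-J})\sum_{j=0}^J2^{-(\alpha-2)(J-j)}=O(4^{-J}). \]
Thus $\E|Y-\E M_{uv}|=O(2^{-J})$. Let $Y'$ be the point of $[0,F(1)]$ nearest to $Y$, and return
\[ \widetilde P_{uv}=F^{-1}(Y')\cdot\rho(u,v)^p . \]
By Lemma~\ref{lmm:mean}, $\E M_{uv}$ lies in $[0,F(1)]$ and $F^{-1}$ is $O(1)$-Lipschitz on this interval. The expected error of $\widetilde P_{uv}$ is therefore $O(2^{-J})\rho(u,v)^p$. Choosing $2^J=\Theta(1/\epsilon)$ with a large enough constant proves Theorem~\ref{thm:sketch}.

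\section{Graph sparsification}\label{sec:sparsify}
In this section we prove the upper bound in Theorem~\ref{thm:main}. Connected components can be sparsified separately, so let $G=(V,E,w)$ be connected, with $n$ vertices and $m\geq n$ edges. Let $\gamma=(n/m)^{1/p}$.

\subsection{Covering the edge energies}
Define
\[ D=\mathrm{conv}\left\{(w_{uv}|x_u-x_v|^p)_{uv\in E}:x\in\R^V,\ \En_G(x)\leq1\right\}\subset\R^E . \]
This set contains $0$. It is compact, since we may fix $x$ to be zero at one vertex.

\begin{lemma}\label{lmm:cover}
$D$ can be covered by $2^{O(m)}$ axis-parallel cubes of side $\gamma/m$.
\end{lemma}
\begin{proof}
Fix $a\in D$. It is a convex combination, with coefficients $\lambda_1,\ldots,\lambda_d$, of vectors arising from some $x^1,\ldots,x^d\in\R^V$. Let $x_u=(\lambda_j^{1/p}x^j_u)_{j\in[d]}\in\R^d$. Then $a_{uv}=w_{uv}\norm{x_u-x_v}^p$ for every edge, and $\sum_ea_e\leq1$. We describe $a$ in three steps.

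\emph{Coarse lengths.}
Let $\kappa_e=\lfloor ma_e\rfloor+1$. These are positive integers with sum at most $2m$, so there are at most $\binom{2m}{m}\leq4^m$ possible vectors $\kappa$. Give edge $e$ the length $(\kappa_e/(mw_e))^{1/p}$, and let $\rho$ be the resulting shortest-path metric. The length of an edge $uv$ is at least $\norm{x_u-x_v}$. By the triangle inequality, $\norm{x_u-x_v}\leq\rho(u,v)$ for all $u,v\in V$. Moreover,
\[ \sum_{uv\in E}w_{uv}\rho(u,v)^p\leq\sum_{e\in E}\kappa_e/m\leq2 . \]

\emph{Refinement.}
Apply Theorem~\ref{thm:sketch} to $\rho$ with accuracy $\gamma$. The expected length of the sketch is $O(\gamma^{-p}n)=O(m)$. The vector $\tilde a=(w_{uv}\widetilde P_{uv})_{uv\in E}$ satisfies $\E\norm{\tilde a-a}_1\leq2\gamma$. By Markov's inequality, some outcome of the sketch has length $O(m)$ and also satisfies $\norm{\tilde a-a}_1\leq6\gamma$. Fix such an outcome. Since $\tilde a$ is determined by $\kappa$ and the sketch, it belongs to a set of $2^{O(m)}$ vectors that does not depend on $a$.

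\emph{Correction.}
Let $z_e=\lfloor m(a_e-\tilde a_e)/\gamma\rfloor$. This is an integer vector with $\norm{z}_1\leq7m$, and there are at most $2^m\binom{8m}{m}\leq2^{9m}$ such vectors. The point $a$ lies in the cube $\tilde a+\frac{\gamma}{m}(z+[0,1]^E)$.
\end{proof}

\subsection{Partial coloring}
\begin{lemma}\label{lmm:coloring}
Let $Q=-Q$ be a nonempty compact convex subset of $\R^m$ that is covered by at most $A^m$ axis-parallel cubes of side $\lambda>0$, where $A\geq1$. Then there is $\chi\in[-1,1]^m$ with at least $m/2$ coordinates in $\{-1,1\}$, such that $|\ip{\chi}{a}|\leq10A^2m\lambda$ for every $a\in Q$.
\end{lemma}
\begin{proof}
Let $L=\lfloor4A^2\rfloor+1\leq5A^2$, and consider the grid $\{2\lambda,4\lambda,\ldots,2L\lambda\}^m$. Call a grid point \emph{bad} if it agrees with some $a\in Q$ in more than $m/2$ coordinates. An interval of length $\lambda$ contains at most one multiple of $2\lambda$. A bad point is therefore determined by a cube containing $a$, the set of coordinates of agreement, and its values in the other coordinates. The number of bad points is thus at most $A^m2^mL^{m/2}<L^m$. Fix a grid point $\theta$ that is not bad.

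By the minimax theorem, the biaffine function $\ip{\chi}{\theta-a}$ has a saddle point on $[-1,1]^m\times Q$. That is, there are $\chi\in[-1,1]^m$ and $a^*\in Q$ such that
\[ \ip{\chi'}{\theta-a^*}\leq\ip{\chi}{\theta-a^*}\leq\ip{\chi}{\theta-a}\qquad\text{for all }\chi'\in[-1,1]^m,\ a\in Q. \]
The left inequality forces $\chi_e=\mathrm{sign}(\theta_e-a^*_e)$ whenever $\theta_e\neq a^*_e$. Since $\theta$ is not bad, this happens in at least $m/2$ coordinates. Taking $\chi'=0$ gives $\ip{\chi}{a}\leq\ip{\chi}{\theta}\leq2Lm\lambda$ for all $a\in Q$. The symmetry of $Q$ completes the proof.
\end{proof}

\subsection{Removing edges}
\begin{lemma}\label{lmm:step}
There is a constant $C=C(p)$ and a reweighted subgraph $G'$ of $G$ with at most $3m/4$ edges, such that $|\En_{G'}(x)-\En_G(x)|\leq C\gamma\cdot\En_G(x)$ for all $x\in\R^V$.
\end{lemma}
\begin{proof}
The difference body $Q=D-D$ is compact, convex and symmetric, and it contains $D$. By Lemma~\ref{lmm:cover}, it is covered by $2^{O(m)}$ cubes of side $2\gamma/m$. Lemma~\ref{lmm:coloring} gives $\chi\in[-1,1]^E$ with $|\ip{\chi}{a}|\leq C\gamma$ for all $a\in D$. After replacing $\chi$ by $-\chi$ if needed, at least $m/4$ of its coordinates equal $-1$. Let $G'$ have the weights $(1+\chi_e)w_e$, with the edges of weight zero removed. If $\En_G(x)\leq1$, then
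\[ |\En_{G'}(x)-\En_G(x)|=\Bigl|\sum_{uv\in E}\chi_{uv}w_{uv}|x_u-x_v|^p\Bigr|\leq C\gamma, \]
and the general case follows by homogeneity.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Choose $m^*=O(\epsilon^{-p}n)$ with $m^*\geq n$ and
\[ \frac{C(n/m^*)^{1/p}}{1-(3/4)^{1/p}}\leq\frac\epsilon2 . \]
Apply Lemma~\ref{lmm:step} as long as the current graph has more than $m^*$ edges. Each round has relative error less than $1$, so only constant vectors have zero energy, and the graph stays connected. Counting the rounds backward from $t=0$, round $t$ starts with at least $(4/3)^tm^*$ edges. The relative errors therefore sum to at most $\epsilon/2$. The final graph has at most $m^*$ edges, and its energy lies between $(1-\epsilon/2)\En_G$ and $e^{\epsilon/2}\En_G\leq(1+\epsilon)\En_G$.
\end{proof}

\section{Other exponents, flows, and $L_p$-valued functions}\label{sec:other}
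We first record two consequences that follow by standard arguments.

A $(p,\epsilon)$-sparsifier is also an $(s,\epsilon)$-sparsifier for every $0<s<p$~\cite{Nao11}. Indeed, a two-sided fractional Brownian motion $B$ with Hurst index $s/p$ satisfies $\E|B(y)-B(y')|^p=c_p|y-y'|^s$. It suffices to apply~\eqref{eq:sparsifier} to $(B(x_u))_{u\in V}$ and take expectations. A single subgraph with $O(\epsilon^{-p}n)$ edges thus preserves cuts, the Laplacian quadratic form, and all energies with exponent up to $p$.

The second consequence concerns flows. Given edge capacities $c_e>0$ and a demand vector $b\in\R^V$ with zero sum, the \emph{$\ell_q$ routing cost} of $b$ is the minimum of $\norm{(f_e/c_e)_{e\in E}}_q$ over flows $f$ that route $b$.

\begin{corollary}\label{cor:flows}
Let $1<q<2$, $p=q/(q-1)$ and $0<\epsilon\leq1/2$. Every connected capacitated graph on $n$ vertices has a subgraph with $O(\epsilon^{-p}n)$ edges and new capacities that preserves the $\ell_q$ routing cost of every demand up to a factor of $1\pm\epsilon$.
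\end{corollary}
\begin{proof}
By duality, the cost of $b$ equals $\max\{\ip{b}{x}:\sum_{uv}c_{uv}^p|x_u-x_v|^p\leq1\}$. Apply Theorem~\ref{thm:main} to the weights $c_e^p$, and use the $p$-th roots of the new weights as capacities. The cost changes by a factor between $(1+\epsilon)^{-1/p}\geq1-\epsilon$ and $(1-\epsilon)^{-1/p}\leq1+\epsilon$.
\end{proof}

For $L_p$-valued functions and powers $s<p$, we reduce to Theorem~\ref{thm:sketch} using stable random variables, in the manner of~\cite{Ind06}.

\begin{proof}[Proof of Theorem~\ref{thm:vector}]
The case $s=p$ follows by integrating~\eqref{eq:sparsifier}, so let $s<p$. In this proof constants may also depend on $s$. Every $n$-point subset of $L_p$ embeds isometrically into $\ell_p^{n^2}$~\cite{Bal90}, so it suffices to consider functions into that space. For a connected graph with $m\geq n$ edges, let $D$ now be the convex hull of the vectors $(w_{uv}\norm{x_u-x_v}^s)_{uv\in E}$ whose coordinates sum to at most $1$. It is again compact and contains $0$. Let $c=2+p+3p^2/s$ and $\gamma=(n/m)^{1/c}$. We show that Lemma~\ref{lmm:cover} holds for this $D$ and $\gamma$. The rest of Section~\ref{sec:sparsify} then applies with $(n/m)^{1/c}$ in place of $(n/m)^{1/p}$, and gives $O(\epsilon^{-c}n)$ edges.

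Fix $a\in D$. Absorbing the convex coefficients, write $a_{uv}=w_{uv}\sum_j\norm{x^j_u-x^j_v}^s$ for finitely many functions $x^j$. As before let $\kappa_e=\lfloor ma_e\rfloor+1$, and set
\[ r_e=\left(\frac{\kappa_e}{mw_e}\right)^{1/s},\qquad\sigma_e=\frac{ma_e}{\kappa_e}\in[0,1]. \]
Let $\xi_j$ be independent positive stable variables, with $\E\exp(-\lambda\xi_j)=\exp(-\lambda^{s/p})$ for $\lambda\geq0$. Let $y_u$ be the concatenation of the vectors $\xi_j^{1/p}x^j_u$. For an edge $e=uv$, let $X_e=\norm{y_u-y_v}^p/r_e^p$. Then
\[ \E\exp(-\lambda X_e)=\exp(-\lambda^{s/p}\sigma_e). \]
In particular $\E\exp(-X_e)=\exp(-\sigma_e)$, and $\Pr[X_e>K]\leq2\,\E[1-\exp(-X_e/K)]\leq2K^{-s/p}$ for all $K>0$.

Draw $N=\lceil\gamma^{-2}\rceil$ independent copies of $y$, and let $K=(2N/\gamma)^{p/s}$. \emph{Discard} an edge if $X_e>K$ in some copy. Each edge is discarded with probability at most $\gamma$. Give every remaining edge the length $K^{1/p}r_e$. In each connected component of the remaining graph, the shortest-path metric dominates the distances in every copy. Apply Theorem~\ref{thm:sketch} with accuracy $\gamma/K$ to every copy and every component. The expected total length is $O(N(K/\gamma)^pn)=O(\gamma^{-c}n)=O(m)$. For every remaining edge and every copy we obtain $\widetilde X_e\geq0$ with $\E|\widetilde X_e-X_e|\leq\gamma$, conditionally on the copies.

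For a remaining edge, average $\exp(-\widetilde X_e)$ over the copies, move the result to the nearest point of $[\exp(-1),1]$, and let $\tilde\sigma_e$ be minus its natural logarithm. For a discarded edge let $\tilde\sigma_e=0$. The average of the exact values $\exp(-X_e)$ has mean $\exp(-\sigma_e)$ and variance at most $1/N$, and the logarithm is $3$-Lipschitz on $[\exp(-1),1]$. Hence
\[ \E|\tilde\sigma_e-\sigma_e|\leq\gamma+3(\gamma+N^{-1/2})\leq7\gamma . \]
So $\tilde a_e=\kappa_e\tilde\sigma_e/m$ satisfies $\E\norm{\tilde a-a}_1\leq14\gamma$. The vector $\tilde a$ is determined by $\kappa$, the set of discarded edges and the sketches, which take $O(m)$ bits in expectation. Markov's inequality and the correction step now finish the proof as in Lemma~\ref{lmm:cover}, with $\norm{z}_1\leq43m$.
\end{proof}

\section{Lower bounds}\label{sec:lower}
It remains to prove the lower bound in Theorem~\ref{thm:main}. We adapt the argument of~\cite[Section 4]{BSS12}, which tests a sparsifier on a vertex and its neighborhood. If the vertex has $k$ neighbors, we can give each of them a value of magnitude $k^{-1/p}$ while keeping the energy bounded. This is where the exponent $p$ comes from.

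\begin{theorem}[complete graphs]\label{thm:lower}
Let $p>2$, $0<\epsilon\leq1/2$ and $n\geq2$. In any $(p,\epsilon)$-sparsifier of the complete graph on $n$ vertices, every vertex has at least $\min\{(n-1)/4,\ (2^{p+2}\epsilon)^{-p}\}$ neighbors.
\end{theorem}
\begin{proof}
Scale the complete graph $G$ so that every edge has weight $1/(n-1)$, and let $H$ be a sparsifier. Fix a vertex $u$. Let $N$ be its neighborhood in $H$, let $k=|N|$, and let $\omega$ be its weighted degree in $H$. Applying~\eqref{eq:sparsifier} to the indicator $\mathbf 1_u$ gives $\omega\geq1-\epsilon\geq1/2$, and in particular $k\geq1$. Suppose $k\leq(n-1)/4$.

Let $t=k^{-1/p}\leq1$ and $x^\pm=\mathbf 1_u\pm t\,\mathbf 1_N$. In $G$, the edges at $u$ contribute at most $2^p$ to the energy of $x^\pm$, and the other edges contribute at most $kt^p=1$. Thus $\En_G(x^\pm)\leq2^{p+1}$.

In both graphs, only the edges between $u$ and $N$ contribute differently to $x^-$ and to $x^+$. Writing $g=(1+t)^p-(1-t)^p$, we get
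\[ \En_H(x^-)-\En_H(x^+)=\omega g\geq\frac g2,\qquad\En_G(x^-)-\En_G(x^+)=\frac{kg}{n-1}\leq\frac g4 . \]
Since $g\geq(1+t)^2-(1-t)^2=4t$, subtracting and using~\eqref{eq:sparsifier} gives
\[ t\leq\frac g4\leq\epsilon\left(\En_G(x^-)+\En_G(x^+)\right)\leq2^{p+2}\epsilon . \]
Hence $k=t^{-p}\geq(2^{p+2}\epsilon)^{-p}$.
\end{proof}

Summing over the vertices gives $\Omega(\min\{\epsilon^{-p}n,\,n^2\})$ edges, which completes the proof of Theorem~\ref{thm:main}.

\end{document}
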